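\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\En}{\mathcal E}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Conformal Chern--Simons and curl--Sobolev inequalities\\ under a Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal lower bound on the conformally invariant $L^{3/2}$ norm of the curvature of an $\mathrm{SU}(N)$ connection on $\Sp^3$ in terms of its Chern--Simons invariant. The bound is the isoperimetric profile of the round $\Sp^4$, and the smooth equality cases are the spherical slices of the basic instanton. The inequality extends to all closed three-manifolds with $\Ric\ge2$. Its abelian limit is a curl--Sobolev inequality, which is sharp whenever the manifold is Sasakian. The proof expands a square built on the Legendre dual of the curvature, and reduces the problem to a scalar Gagliardo--Nirenberg inequality.
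\end{abstract}

\section{Introduction}\label{Sec:Intro}

G.~Wang and M.~Zhang proved in \cite{WZ1} that, on the three-sphere, Hopf fields have the least $L^{3/2}$ norm among divergence free vector fields of given helicity. This settled a problem going back to T.~Rivi\`ere \cite{Ri}. Helicity is the Chern--Simons invariant of an abelian connection, and the same question can be asked of a non-abelian one: how much curvature, measured in the conformally invariant norm, is needed to carry a given Chern--Simons invariant? Neither quantity is then homogeneous and the invariant is only defined modulo~$1$, so the unknown is a whole function instead of a constant. As far as we know, this function had not been determined. We shall compute it, and show that it also gives a lower bound on any manifold whose Ricci curvature is at least that of the sphere.

\medskip Throughout, $(M,g)$ is a closed, connected, oriented three-manifold with
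\[
\Ric\ge2\,g\,,\qquad\nu:=\frac{\mathrm{vol}(M,g)}{2\,\pi^2}\,.
\]
We denote by $d\sigma$ the Riemannian \emph{probability} measure and by $\|\cdot\|_p$ the norm of $L^p(M,d\sigma)$. For $N\ge2$, we equip $\mathfrak{su}(N)$ with $\ip XY=-2\tr(XY)$. Since $\mathrm{SU}(N)$ bundles over $M$ are trivial, a connection is an $\mathfrak{su}(N)$-valued $1$-form $A$. Its curvature, its magnetic field and its Chern--Simons invariant are
\[
F_A=dA+A\wedge A\,,\quad B_A=*F_A\,,\quad\CS(A)=-\frac1{8\,\pi^2}\int_M\tr\big(A\wedge dA+\tfrac23\,A\wedge A\wedge A\big)\,.
\]
In an orthonormal frame, $|B|^2=\sum_i|B_i|^2$. Gauge transformations change $\CS$ by integers. Let $\Sigma\subset\R$ be the set of the values of $\CS$ on flat connections. As $\pi_1(M)$ is finite, $\Sigma$ is a finite union of cosets of $\Z$, and $\Sigma=\Z$ if $M=\Sp^3$.

\begin{thm}\label{Thm:Main} Let $A$ be a smooth $\mathrm{SU}(N)$ connection on $M$ and $t\in[0,\frac12]$. If
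\[
\dist\big(\CS(A),\Sigma\big)\ge\nu\,(3\,t^2-2\,t^3)\,,
\]
then
\begin{equation}\label{Ineq:Main}
\|B_A\|_{3/2}\ge4\sqrt3\;t\,(1-t)\,.
\end{equation}
\end{thm}

There is no smallness or symmetry assumption, and the constants do not depend on~$N$. By density, the result holds for $A\in W^{1,3/2}$. A cap of $\Sp^4$ with volume fraction $3\,t^2-2\,t^3$ has boundary area proportional to $(t\,(1-t))^{3/2}$. Theorem~\ref{Thm:Main} is thus an inequality of L\'evy--Gromov type, in which $\CS$ is the volume and $\int|B_A|^{3/2}$ is the area.

\medskip On the unit sphere $\Sp^3$, take an oriented orthonormal coframe of Killing forms such that $d\theta^1=2\,\theta^2\wedge\theta^3$, and cyclically. Let $T_1$, $T_2$, $T_3$ be $-\frac i2$ times the Pauli matrices, placed in the upper left block of $\mathfrak{su}(N)$. The connections
\[
A_t:=-\,2\,t\sum_{j=1}^3\theta^j\,T_j\,,\qquad0<t<1\,,
\]
are the restrictions to concentric spheres of the instanton of \cite{BPST}. For $t=0$ and $t=1$, the same formula defines flat connections.

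\begin{thm}\label{Thm:Sphere} Let $A$ be a smooth $\mathrm{SU}(N)$ connection on $\Sp^3$ and let $t\in[0,1]$ be such that $\CS(A)\equiv3\,t^2-2\,t^3$ modulo $1$. Then \eqref{Ineq:Main} holds. There is equality if and only if $A$ is gauge equivalent to $\psi^*A_t$ for some orientation preserving conformal diffeomorphism $\psi$ of $\Sp^3$.
\end{thm}

The bound is therefore optimal for every value of the invariant. By H\"older's inequality it passes to all $L^p$ norms with $p>3/2$. No such bound exists for $p<3/2$, since $\|B_{\psi^*A_t}\|_p\to0$ when $\psi$ concentrates. The same concentration prevents the compactness of minimizing sequences at $p=3/2$.

Linearizing Theorem~\ref{Thm:Main} at the trivial connection extends the three-dimensional inequality of \cite{WZ1}, which we do not use, to variable curvature.

\begin{cor}\label{Cor:Curl} Any smooth real $1$-form $\alpha$ on $M$ satisfies
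\begin{equation}\label{Ineq:Curl}
\Big|\int_M\ip\alpha{\curl\alpha}\,d\sigma\Big|\le\frac12\,\|\curl\alpha\|_{3/2}^2\,.
\end{equation}
If $\tilde g$ is conformal to $g$, any nonzero eigenvalue $\lambda$ of $\curl_{\tilde g}$ satisfies
\begin{equation}\label{Ineq:Eigen}
|\lambda|\;\mathrm{vol}(M,\tilde g)^{1/3}\ge2\;\mathrm{vol}(M,g)^{1/3}\,.
\end{equation}
If $g$ is Sasakian, both constants are optimal, and $\tilde g=g$ achieves equality in \eqref{Ineq:Eigen}.
\end{cor}

The square on which the proofs rest is expanded in Section~\ref{Sec:Square}. It bounds from below the Lagrange multiplier of a constrained critical point. In Section~\ref{Sec:Duality} we establish this bound for a family of subcritical problems, and in Section~\ref{Sec:Profile} we deduce Theorem~\ref{Thm:Main} from it. Theorem~\ref{Thm:Sphere} is proved in Section~\ref{Sec:Equality}. Section~\ref{Sec:Applications} contains the proof of Corollary~\ref{Cor:Curl} and an isoperimetric inequality for instantons. Algebraic facts, the scalar inequality and a regularity lemma are left to three appendices.

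\medskip We end with some comments on earlier work. In the abelian case, Rivi\`ere \cite{Ri} proved a local form of the conformal inequality, in connection with the $3$-energy of the Hopf map. A.~Enciso, W.~Gerner and D.~Peralta-Salas \cite{EGP} related it to the minimization of the first curl eigenvalue in a conformal class, and showed that the round $\Sp^3$ and $\R\mathrm P^3$ are local minimizers. After \cite{WZ1}, the existence of optimizers on other manifolds was studied in \cite{WZ2}, and an abelian Chern--Simons inequality for maps into $\mathbb C\mathrm P^n$ was obtained in \cite{Zh}.

In the non-abelian case, quadratic bounds on the Chern--Simons functional near flat connections are a standard tool of Floer theory: see for instance \cite{We1}. The connections $A_t$ are well known in physics, for the quadratic Yang--Mills energy. The middle one, $A_{1/2}$, is the sphaleron on $\Sp^3$ considered in \cite{vBH}. D.~Ostrovsky, G.~Carter and E.~Shuryak \cite{OCS} obtained the whole family from the constrained problem among spherically symmetric fields.

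Several of our tools are classical. The Bochner formula with its cubic term is the one behind the gap theorems of J.-P.~Bourguignon and H.B.~Lawson \cite{BL}; in dimension four it is combined with a sharp Sobolev inequality in \cite{GKS}. Using a trace free tensor adapted to a conformal factor is in the spirit of M.~Obata \cite{Ob}. Estimating an isoperimetric profile through its Lagrange multiplier is familiar for hypersurfaces \cite{Gr,BP}. The scalar inequality is due to M.~del Pino and J.~Dolbeault \cite{DD}, and the case we need is the one that E.~Carlen, J.A.~Carrillo and M.~Loss \cite{CCL} connected with the Hardy--Littlewood--Sobolev inequality.

\section{Bochner's formula and a square}\label{Sec:Square}

Let $E$ be an $\mathfrak{su}(N)$-valued $1$-form and let $\nabla$ be the Levi-Civita connection coupled with~$A$. In an oriented orthonormal frame we set $Z_{ij}:=(\nabla_iE)_j$ and, summing over repeated indices,
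\[
(\curl_AE)_k:=\epsilon_{ijk}\,Z_{ij}\,,\quad\dv_AE:=Z_{ii}\,,\quad\mathcal Q[E]:=\ip{Z_{ij}}{Z_{ji}}-|\dv_AE|^2\,.
\]
Bianchi's identity reads $\dv_AB_A=0$. The cubic form $\tau(E):=-\,6\,\ip{E_1}{[E_2,E_3]}$ does not depend on the frame. According to Appendix~\ref{App:Algebra},
\begin{equation}\label{Ineq:Cubic}
\tau(E)\le\tfrac2{\sqrt3}\,|E|^3\,.
\end{equation}

\begin{lem}\label{Lem:Bochner} If $A$ and $E$ are of class $H^1$ and $B_A=v\,E$ for a real function $v$, then
\[
\int_M\big(\mathcal Q[E]+2\,|E|^2\big)\,d\sigma\le\int_Mv\,\tau(E)\,d\sigma\,.
\]
\end{lem}

\begin{proof} For arbitrary smooth $A$ and $E$ we have $\nabla_i\nabla_jE_i-\nabla_j\nabla_iE_i=\Ric_{jk}\,E_k+[F_{ij},E_i]$. Taking the scalar product with $E_j$ and integrating by parts gives
\[
\int_M\big(\mathcal Q[E]+\Ric_{jk}\,\ip{E_j}{E_k}\big)\,d\sigma=-\int_M\ip{F_{ij}}{[E_i,E_j]}\,d\sigma\,.
\]
Both sides are continuous on $H^1\times H^1$ because $H^1\subset L^4$. When $B_A=v\,E$, we have $-\ip{F_{ij}}{[E_i,E_j]}=v\,\tau(E)$. It remains to use $\Ric\ge2\,g$.
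\end{proof}

The form $\mathcal Q$ has no sign. The next identity shows that, for the fields which arise in our problem, it nevertheless controls the gradient of $|E|$.

\begin{lem}\label{Lem:Square} At a point where $r:=|E|>0$, let $\xi:=\nabla\log r$ and $Y:=\xi_i\,E_i$. Assume that, at this point,
\[
\curl_AE=\lambda\,E\quad\mbox{and}\quad\dv_AE=-\,\beta\,Y
\]
for real numbers $\lambda$, $\beta$. Let $K$ be the trace free part of $\frac12\,(Z_{ij}+Z_{ji})-\xi_i\,E_j-\xi_j\,E_i$. Then
\begin{equation}\label{Id:Square}
\mathcal Q[E]=|K|^2+2\,|\nabla r|^2-\tfrac23\,(1-\beta)^2\,|Y|^2-\tfrac12\,\lambda^2\,r^2\,.
\end{equation}
Moreover $|Y|\le|\nabla r|$.
\end{lem}

\begin{proof} Let $S$ be the symmetric part of $Z$, so that $Z_{ij}=S_{ij}+\frac\lambda2\,\epsilon_{ijk}\,E_k$ and
\[
\mathcal Q[E]=|S|^2-\tfrac12\,\lambda^2\,r^2-\beta^2\,|Y|^2\,.
\]
Since $\epsilon_{ijk}\,\ip{E_k}{E_j}=0$, we have $\ip{S_{ij}}{E_j}=\ip{Z_{ij}}{E_j}=r^2\,\xi_i$. The tensor $P_{ij}:=\xi_i\,E_j+\xi_j\,E_i$ therefore satisfies
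\[
\ip SP=2\,|\nabla r|^2\,,\quad|P|^2=2\,|\nabla r|^2+2\,|Y|^2\,,\quad S_{ii}-P_{ii}=-\,(\beta+2)\,Y\,.
\]
Expanding the square, we get
\[
|K|^2=|S|^2-2\,|\nabla r|^2+2\,|Y|^2-\tfrac13\,(\beta+2)^2\,|Y|^2\,,
\]
and \eqref{Id:Square} follows from $\frac13\,(\beta+2)^2-2-\beta^2=-\frac23\,(1-\beta)^2$. The bound on $Y$ is the Cauchy--Schwarz inequality.
\end{proof}

The coefficient of $|\nabla r|^2$ in \eqref{Id:Square} is exactly the one required by the following Gagliardo--Nirenberg inequality, which is deduced from \cite{DD} in Appendix~\ref{App:GN}.

\begin{lem}\label{Lem:GN} Any nonnegative $f\in H^1(M)$ satisfies
\[
\int_Mf^4\,d\sigma\le\|f\|_3^2\int_M\big(|\nabla f|^2+f^2\big)\,d\sigma\,.
\]
If $M=\Sp^3$ and $f\not\equiv0$ achieves equality, then $f^2\,g$ is a constant multiple of $\psi^*g$ for some orientation preserving conformal diffeomorphism $\psi$.
\end{lem}

To see how the three lemmas combine, consider
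\[
\En(A):=\int_MW(B_A)\,d\sigma\,,\qquad W(B):=\tfrac23\,|B|^{3/2}\,.
\]
The Legendre dual variable of $B$ is $E=\nabla W(B)=|B|^{-1/2}B$, that is, $B=|E|\,E$. The first variations are
\begin{equation}\label{Eqn:Variations}
d\En(A)\,a=\int_M\ip E{\curl_Aa}\,d\sigma\,,\qquad d\,\CS(A)\,a=\frac\nu4\int_M\ip{B_A}a\,d\sigma\,,
\end{equation}
so that a critical point of $\En$ at fixed $\CS$ solves $\curl_AE=\mu\,B_A$ for some $\mu\in\R$. Suppose that it is smooth and that $B_A$ does not vanish. By Bianchi's identity, Lemma~\ref{Lem:Square} applies with $\beta=1$ and $\lambda=\mu\,r$. Lemma~\ref{Lem:Bochner} and \eqref{Ineq:Cubic} give
\[
2\int_M\big(|\nabla r|^2+r^2\big)\,d\sigma\le\tfrac12\,\big(\mu^2+\tfrac4{\sqrt3}\big)\int_Mr^4\,d\sigma\,,
\]
and Lemma~\ref{Lem:GN} turns this into
\begin{equation}\label{Ineq:Gap}
\big(\mu^2+\tfrac4{\sqrt3}\big)\,\|B_A\|_{3/2}\ge4\,.
\end{equation}
This is an equality for every $A_t$ with $0<t<1$. However, we do not know in advance that minimizers exist, and the equation degenerates where $B_A=0$. For these reasons we shall work with truncated energies.

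\section{Duality and truncated energies}\label{Sec:Duality}

The density $W$ is the infimum over $v>0$ of $\frac{|B|^2}{2\,v}+\frac{v^3}6$. For $\delta\in(0,1)$, we define
\[
W_\delta(B):=\min_{\delta\le v\le1/\delta}\Big(\frac{|B|^2}{2\,v}+\frac{v^3}6\Big)\,,\qquad\En_\delta(A):=\int_MW_\delta(B_A)\,d\sigma\,.
\]
The function $W_\delta$ is convex, it lies between $\frac\delta2\,|B|^2$ and $\frac12\,|B|^2+\frac16$, and it decreases to $W$ as $\delta\to0$. Let $[x]_\delta$ be the point of $[\delta,1/\delta]$ closest to $x$. The minimum is achieved at $v=[\,|B|^{1/2}]_\delta$, and $W_\delta$ has the Lipschitz gradient $E:=B/v$. Considering in turn the three possible positions of $|B|^{1/2}$ with respect to $[\delta,1/\delta]$, we find that
\begin{equation}\label{Eqn:Dual}
B=v\,E\,,\qquad v=[r]_\delta\,,\qquad r:=|E|\,.
\end{equation}
With $y=\sqrt{r/v}$, we also have
\begin{equation}\label{Ineq:Excess}
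W_\delta(B)-W(B)=\tfrac16\,v^3\,(y-1)^2\,(3\,y^2+2\,y+1)\ge\tfrac16\,v\,(r-v)^2\,.
\end{equation}

\begin{prop}\label{Prop:Gap} Let $A$ be a non-flat connection of class $H^1$ with $\En_\delta(A)\le2$. Assume that $E=\nabla W_\delta(B_A)$ solves $\curl_AE=\mu\,B_A$ in the sense of distributions, for some $\mu\in\R$. Then
\[
\big(\mu^2+\tfrac4{\sqrt3}\big)\,\Big(\|B_A\|_{3/2}+C\,\delta+C\,\sqrt{\En_\delta(A)-\En(A)}\,\Big)\ge4\,,
\]
where $C$ depends only on $(M,g)$.
\end{prop}

\begin{proof} By Lemma~\ref{Lem:Regularity} in Appendix~\ref{App:Regularity}, $E\in H^1$. Hence $r$ and $v$ are in $H^1$ and $\nabla v=\beta\,\nabla r$, where $\beta$ is the characteristic function of $\{\delta<r<1/\delta\}$. Bianchi's identity $\dv_A(v\,E)=0$ shows that, almost everywhere on $\{r>0\}$, the assumptions of Lemma~\ref{Lem:Square} hold with this $\beta$ and with $\lambda=\mu\,v$. Almost everywhere on $\{r=0\}$, both $Z$ and $\nabla r$ vanish. From Lemmas~\ref{Lem:Bochner} and~\ref{Lem:Square} and from \eqref{Ineq:Cubic} we obtain
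\begin{equation}\label{Ineq:I}
I:=\int_M\Big(\tfrac{4+2\,\beta}3\,|\nabla r|^2+2\,r^2\Big)\,d\sigma\le\int_M\Big(\tfrac12\,\mu^2\,v^2\,r^2+\tfrac2{\sqrt3}\,v\,r^3\Big)\,d\sigma\,.
\end{equation}
Notice that $I>0$, as $A$ is not flat.

Let $f:=v-\delta$ and $w:=4\,\delta\,v+3\,v\,(r-v)_+$. We claim that
\begin{equation}\label{Ineq:Pointwise}
\max\{v^2\,r^2,\,v\,r^3\}\le f^4+w\,r^2\,.
\end{equation}
If $r\le\delta$, the left hand side is $\delta^2\,r^2\le w\,r^2$. If $r>\delta$, then $v\le r$, the left hand side is $v\,r^3$, and it suffices to add the inequalities $v\,r^3-v^4\le3\,v\,(r-v)\,r^2$ and $v^4-f^4\le4\,\delta\,v\,r^2$.

We have $0\le f\le\min\{r,v\}$, hence $f^2\le|B_A|$, and $\nabla f=\beta\,\nabla r$. Lemma~\ref{Lem:GN} yields
\[
\int_Mf^4\,d\sigma\le\tfrac12\,\|B_A\|_{3/2}\;I\,.
\]
By the inequalities of H\"older and Sobolev, $\int_Mw\,r^2\,d\sigma\le\|w\|_{3/2}\,\|r\|_6^2\le C\,\|w\|_{3/2}\,I$. Finally $\|v\|_3^3\le6\,\En_\delta(A)\le12$, so that \eqref{Ineq:Excess} gives
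\[
\|w\|_{3/2}\le4\,\delta\,\|v\|_3+3\,\|v\|_3^{1/2}\Big(\int_Mv\,(r-v)^2\,d\sigma\Big)^{1/2}\le C\,\delta+C\,\sqrt{\En_\delta(A)-\En(A)}\,.
\]
We insert \eqref{Ineq:Pointwise} and these three estimates in \eqref{Ineq:I}, and divide by $I/4$.
\end{proof}

\section{Comparison of the profiles}\label{Sec:Profile}

For $t\in(0,1)$, let
\[
h(t):=3\,t^2-2\,t^3\,,\quad s(t):=\big(4\sqrt3\;t\,(1-t)\big)^{1/2}\,,\quad e(t):=\tfrac23\,s(t)^3\,,\quad\mu_\star(t):=\frac{2\,(1-2\,t)}{s(t)}\,.
\]
On the sphere, $h(t)=\CS(A_t)$ and $e(t)=\En(A_t)$: see Appendix~\ref{App:Algebra}. A direct computation gives
\begin{equation}\label{Id:Model}
e'=4\,\mu_\star\,h'\qquad\mbox{and}\qquad\big(\mu_\star^2+\tfrac4{\sqrt3}\big)\,s^2=4\,.
\end{equation}
Let $e_\star:=e(\frac12)=\frac23\,3^{3/4}<2$. We define $G$ on $[0,e_\star)$ by $G(0)=0$ and $G(e(t))=h(t)$ for $t\in(0,\frac12)$. It is of class $C^1$, with $G'(0)=0$ and $G'(e(t))=1/(4\,\mu_\star(t))$.

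\begin{proof}[Proof of Theorem~\ref{Thm:Main}] Let $D(A):=\nu^{-1}\dist(\CS(A),\Sigma)$. Since $h$ and $e$ are increasing on $(0,\frac12)$, it is enough to prove that
\begin{equation}\label{Ineq:Profile}
D(A)\le G\big(\En(A)\big)\quad\mbox{whenever}\quad\En(A)<e_\star\,.
\end{equation}
Assume that this fails for a connection $\bar A$, with energy $e_0<e_\star$.

\smallskip\noindent\emph{Step 1: a penalized problem.} Fix $e_1\in(e_0,e_\star)$ and $\eta>0$ with $D(\bar A)>G(e_0)+\eta\,(2+e_0)$. Choose $\Psi\in C^1([0,\infty))$ such that $\Psi'\ge\eta$ everywhere and
\[
\Psi(x)=G(x)+\eta\,(1+x)\;\mbox{ on }[0,e_0]\,,\quad\Psi'\ge G'+\eta\;\mbox{ on }[0,e_1]\,,\quad\Psi(e_1)\ge\tfrac1{2\,\nu}+\eta\,.
\]
Mollifying $\dist(\cdot,\Sigma)$, we get a smooth $1$-periodic function $\chi$ with $|\chi'|\le1$ and $|\chi-\dist(\cdot,\Sigma)|\le\eta\,\nu$. On $H^1$ connections, consider the gauge invariant functionals
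\[
J:=\nu^{-1}\,\chi(\CS)-\Psi(\En)\,,\qquad J_\delta:=\nu^{-1}\,\chi(\CS)-\Psi(\En_\delta)\,,
\]
and let $m$ and $m_\delta$ be their suprema, which are finite. We have $m\ge J(\bar A)>0$. By dominated convergence, $J_\delta$ increases pointwise to $J$ as $\delta\to0$. Hence $m_\delta\to m$, and from now on $\delta$ is so small that $m_\delta>0$.

\smallskip\noindent\emph{Step 2: maximizers.} Along a maximizing sequence for $J_\delta$, the energy $\En_\delta$ is bounded, and so is the curvature in $L^2$. By K.~Uhlenbeck's theorem (\cite{Uh}, \cite[Theorem~A]{We2}), which applies because $2>\frac12\dim M$, a subsequence converges weakly in $H^1$ after gauge transformations of class $H^2$. It then converges strongly in $L^4$. Thus $\CS$ passes to the limit and the curvatures converge weakly in $L^2$. Since $W_\delta$ is convex and $\Psi$ is increasing, the limit $A^\delta$ is a maximizer.

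On flat connections, which are gauge equivalent to smooth ones, we have $J_\delta\le\eta-\Psi(0)=0$. We also have $J_\delta\le0$ wherever $\En_\delta\ge e_1$, because $D\le1/(2\,\nu)$. So $A^\delta$ is not flat, and $x_\delta:=\En_\delta(A^\delta)<e_1$. Computing the first variation as in \eqref{Eqn:Variations}, we see that $A^\delta$ satisfies the assumptions of Proposition~\ref{Prop:Gap}, with a multiplier such that
\[
|\mu|=\frac{|\chi'(\CS(A^\delta))|}{4\,\Psi'(x_\delta)}\le\frac1{4\,\Psi'(x_\delta)}\,.
\]

\smallskip\noindent\emph{Step 3: the limit $\delta\to0$.} No compactness of the connections $A^\delta$ is needed here. Indeed, the error term of Proposition~\ref{Prop:Gap} tends to zero because
\[
0\le\eta\,\big(\En_\delta(A^\delta)-\En(A^\delta)\big)\le J(A^\delta)-J_\delta(A^\delta)\le m-m_\delta\,.
\]
Along a subsequence, $x_\delta$ and $\En(A^\delta)$ have a common limit $x\in[0,e_1]$, and we obtain
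\[
\Big(\frac1{16\,\Psi'(x)^2}+\frac4{\sqrt3}\Big)\,\big(\tfrac32\,x\big)^{2/3}\ge4\,.
\]
Hence $x>0$, say $x=e(t)$ with $t\in(0,\frac12)$, and $(\frac32\,x)^{2/3}=s(t)^2$. But $\Psi'(x)>G'(x)=1/(4\,\mu_\star(t))$, so the left hand side is strictly less than $4$ by \eqref{Id:Model}. This contradiction proves~\eqref{Ineq:Profile}.
\end{proof}

\section{Optimal connections on the sphere}\label{Sec:Equality}

In this section $M=\Sp^3$, so that $\nu=1$ and $\Sigma=\Z$.

\begin{proof}[Proof of Theorem~\ref{Thm:Sphere}] Let $\Phi$ be the continuous $1$-periodic function such that $\Phi(h(t))=e(t)$ for $t\in(0,1)$. As $h(1-t)=1-h(t)$, Theorem~\ref{Thm:Main} says that $\En\ge\Phi(\CS)$, which is \eqref{Ineq:Main} for all $t\in[0,1]$. Equality holds for $\psi^*A_t$, by Appendix~\ref{App:Algebra} and conformal invariance.

Conversely, let $A$ be a smooth connection for which equality holds. If $t=0$ or $t=1$, then $A$ is flat and there is nothing more to prove. Let $t\in(0,1)$, and write $B=B_A$, $v=|B|^{1/2}$, $s=s(t)=\|v\|_3$ and $\mu=\mu_\star(t)$. We set $E=B/v$ where $v>0$ and $E=0$ elsewhere. Since $A$ minimizes $\En-\Phi(\CS)$, it follows from \eqref{Eqn:Variations} and \eqref{Id:Model} that
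\[
\curl_AE=\mu\,v\,E\quad\mbox{on }\{v>0\}\,.
\]

\smallskip\noindent\emph{Step 1: the zeros of $B$.} We apply Lemma~\ref{Lem:Bochner} to the Lipschitz form $E^\delta:=B/\max\{v,\delta\}$. On $\{v>\delta\}$, Lemma~\ref{Lem:Square} with $\beta=1$ gives
\[
\mathcal Q[E^\delta]=|K|^2+2\,|\nabla v|^2-\tfrac12\,\mu^2\,v^4\,.
\]
Almost everywhere on $\{v\le\delta\}$ we have $\delta^2\,\mathcal Q[E^\delta]=|\nabla B|^2-|\curl_AB|^2$, by Bianchi's identity. Where $v>0$, the two terms of $\curl_AB=\nabla v\times E+\mu\,v^2\,E$ are orthogonal, so that
\[
|\curl_AB|^2\le v^2\,|\nabla v|^2+\mu^2\,v^6\,,\qquad\mbox{while}\qquad|\nabla B|^2\ge\big|\nabla|B|\big|^2=4\,v^2\,|\nabla v|^2\,.
\]
Almost everywhere on $\{v=0\}$ we have $\nabla B=0$. Therefore $\mathcal Q[E^\delta]\ge-\,\mu^2\,\delta^4$ on $\{v\le\delta\}$. It follows that $(v-\delta)_+$ stays bounded in $H^1$ as $\delta\to0$, so that $v\in H^1$. In the limit we find
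\begin{align*}
\int_{\{v>0\}}|K|^2\,d\sigma+2\int_{\Sp^3}\big(|\nabla v|^2+v^2\big)\,d\sigma
&\le\int_{\Sp^3}\big(\tfrac12\,\mu^2\,v^4+v\,\tau(E)\big)\,d\sigma\\
&\le\frac2{s^2}\int_{\Sp^3}v^4\,d\sigma\le2\int_{\Sp^3}\big(|\nabla v|^2+v^2\big)\,d\sigma\,,
\end{align*}
by \eqref{Ineq:Cubic}, \eqref{Id:Model} and Lemma~\ref{Lem:GN}. Hence $K=0$, \eqref{Ineq:Cubic} is an equality everywhere, and $v$ is optimal in Lemma~\ref{Lem:GN}. Let $\psi$ be given by that lemma. The connection $(\psi^{-1})^*A$ is again a case of equality, and its curvature has constant length. We may thus assume that $v\equiv s$.

\smallskip\noindent\emph{Step 2: identification of $A$.} Now $\xi=0$ and $\dv_AE=0$, so $K=0$ means that $\nabla B$ is antisymmetric. Since $\curl_AB=2\,(1-2\,t)\,B$, we get
\[
(\nabla_iB)_j=(1-2\,t)\,\epsilon_{ijk}\,B_k\,.
\]
Write $B=-\,4\,t\,(1-t)\,\theta^j\,U_j$, so that $\sum_j|U_j|^2=3$. By the equality case of \eqref{Ineq:Cubic}, the $\mathfrak{su}(N)$-valued functions $U_j$ satisfy $|U_j|=1$ and $[U_i,U_j]=\epsilon_{ijk}\,U_k$. Using $(\nabla_i\theta^k)_j=\epsilon_{ijk}$, the equation for $B$ becomes
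\[
dU_j+[A,U_j]=-\,2\,t\,\epsilon_{ijk}\,\theta^i\,U_k\,.
\]
In other words, each $U_j$ is parallel for $A':=A+2\,t\,\theta^i\,U_i$. The curvature of $A=A'-2\,t\,\theta^i\,U_i$ is then computed as for $A_t$:
\[
B=B_{A'}-4\,t\,(1-t)\,\theta^j\,U_j=B_{A'}+B\,.
\]
So $A'$ is flat. After a gauge transformation, $A'=0$ and the $U_j$ are constant. They define a representation of $\mathfrak{su}(2)$ on $\mathbb C^N$ whose weights, the eigenvalues of $i\,U_3$, have squares adding up to $\frac12\,|U_3|^2=\frac12$. It must be the sum of the spin $\frac12$ representation and a trivial one. A constant gauge transformation then brings $U_j$ to $T_j$, and $A$ to $A_t$.
\end{proof}

\section{Helicity and instantons}\label{Sec:Applications}

\begin{proof}[Proof of Corollary~\ref{Cor:Curl}] We apply \eqref{Ineq:Profile} to $A=\varepsilon\,\alpha\,T_3$, for which $|B_A|=\varepsilon\,|\curl\alpha|$. Since $0$ is an isolated point of $\Sigma$, for $\varepsilon>0$ small we have
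\[
D(A)=\frac{\varepsilon^2}8\,\Big|\int_M\ip\alpha{\curl\alpha}\,d\sigma\Big|\,,\qquad G\big(\En(A)\big)=\frac{\varepsilon^2}{16}\,\|\curl\alpha\|_{3/2}^2+O(\varepsilon^3)\,.
\]
This gives \eqref{Ineq:Curl}. In terms of the conformal invariant $X:=\big(\int_M|d\alpha|^{3/2}\,d\mathrm{vol}\big)^{4/3}$, it reads $|\int_M\alpha\wedge d\alpha|\le\frac12\,\mathrm{vol}(M,g)^{-1/3}\,X$. If $\curl_{\tilde g}\alpha=\lambda\,\alpha$ with $\lambda\ne0$, H\"older's inequality shows that
\[
\Big|\int_M\alpha\wedge d\alpha\Big|=\frac1{|\lambda|}\int_M|d\alpha|_{\tilde g}^2\,d\mathrm{vol}_{\tilde g}\ge\frac X{|\lambda|\;\mathrm{vol}(M,\tilde g)^{1/3}}\,,
\]
and \eqref{Ineq:Eigen} follows. The contact form of a Sasakian metric satisfies $|\alpha|=1$ and $\curl\alpha=\pm\,2\,\alpha$, so it achieves equality in both inequalities.
\end{proof}

A Sasakian three-manifold has $\Ric\ge2\,g$ exactly when its transverse Gauss curvature is at least $4$. Corollary~\ref{Cor:Curl} therefore identifies the global minimizer of the first curl eigenvalue in an infinite dimensional family of conformal classes, which contains those of the Berger spheres with shortened fibres.

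Our last result is an analogue, for instantons, of Bol's isoperimetric inequality for surfaces. We write $|F|^2=\sum_{i<j}|F_{ij}|^2$.

\begin{cor}\label{Cor:Instanton} Consider a smooth self-dual or anti-self-dual $\mathrm{SU}(N)$ connection on the closed unit ball of $\R^4$, with curvature $F$. If $t\in[0,1]$ and
\[
\frac1{16\,\pi^2}\int_{|x|<1}|F|^2\,dx\equiv3\,t^2-2\,t^3\pmod1\,,
\]
then
\[
\Big(\int_{\Sp^3}|F|^{3/2}\,d\sigma\Big)^{2/3}\ge4\sqrt6\;t\,(1-t)\,.
\]
The basic instantons centred at the origin achieve equality.
\end{cor}

\begin{proof} Let $A$ be the restriction of the connection to $\Sp^3$. By Stokes' formula and the duality equation, $\CS(A)=\pm\frac1{16\,\pi^2}\int_{|x|<1}|F|^2\,dx$, and $|F|^2=2\,|B_A|^2$ on $\Sp^3$. As $-\,h(t)\equiv h(1-t)$, Theorem~\ref{Thm:Sphere} applies for either sign. For the basic instanton of scale $\ell$, we have $A=A_t$ with $t=1/(1+\ell^2)$.
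\end{proof}

\appendix

\section{Brackets and homogeneous connections}\label{App:Algebra}

If $X=i\,\mathrm{diag}(x_1,\dots,x_N)$, then $[X,\cdot\,]$ multiplies the $(j,k)$ entry of a matrix by $i\,(x_j-x_k)$, and $(x_j-x_k)^2\le2\sum_lx_l^2=|X|^2$. By conjugation, $|[X,Y]|\le|X|\,|Y|$ on $\mathfrak{su}(N)$. Hence
\[
\tau(E)\le6\,|E_1|\,|E_2|\,|E_3|\le6\,\big(\tfrac13\,|E|^2\big)^{3/2}\,,
\]
which is \eqref{Ineq:Cubic}. Equality forces $|E_1|=|E_2|=|E_3|=:\rho$ and $[E_2,E_3]=-\,\rho\,E_1$. Since $\tau$ is invariant under cyclic permutations, we then have $[E_i,E_j]=-\,\rho\,\epsilon_{ijk}\,E_k$.

The matrices $T_j$ are orthonormal and $[T_i,T_j]=\epsilon_{ijk}\,T_k$. The curvature of $A_t$ has the component $F_{23}=-\,4\,t\,T_1+4\,t^2\,[T_2,T_3]$, and cyclically. Thus
\[
B_{A_t}=-\,4\,t\,(1-t)\,\theta^j\,T_j\,,\qquad|B_{A_t}|=4\sqrt3\;t\,(1-t)\,.
\]
By \eqref{Eqn:Variations}, $\frac d{dt}\,\CS(A_t)=6\,t\,(1-t)$, so that $\CS(A_t)=3\,t^2-2\,t^3$.

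\section{Gagliardo--Nirenberg inequality and symmetrization}\label{App:GN}

Theorem~1 of \cite{DD}, in dimension $3$ and with $p=2$, states that any nonnegative $u\in L^3(\R^3)$ with $\nabla u\in L^2(\R^3)$ satisfies
\begin{equation}\label{Ineq:DD}
\int_{\R^3}u^4\,dx\le(2\,\pi^2)^{-2/3}\,\Big(\int_{\R^3}u^3\,dx\Big)^{2/3}\int_{\R^3}|\nabla u|^2\,dx\,,
\end{equation}
with equality if and only if $u(x)=a\,(1+b\,|x-x_0|^2)^{-1}$ for some $a\ge0$, $b>0$ and $x_0\in\R^3$.

\begin{proof}[Proof of Lemma~\ref{Lem:GN}] Assume first that $M=\Sp^3$. In stereographic coordinates, $g=\Omega^2\,|dx|^2$ with $\Omega=2/(1+|x|^2)=1-z$, where $z$ is the last coordinate of $\R^4$. On the sphere, $\Delta\Omega=3\,z$ and $|\nabla\Omega|^2=\Omega\,(1+z)$. For $u=\Omega\,f$, an integration by parts gives
\[
\frac1{2\,\pi^2}\int_{\R^3}|\nabla u|^2\,dx=\int_{\Sp^3}\frac{|\nabla(\Omega\,f)|^2}\Omega\,d\sigma=\int_{\Sp^3}\big((1-z)\,|\nabla f|^2+(1-2\,z)\,f^2\big)\,d\sigma\,.
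\]
Inequality \eqref{Ineq:DD} therefore becomes
\[
\int_{\Sp^3}(1-z)\,f^4\,d\sigma\le\|f\|_3^2\int_{\Sp^3}\big((1-z)\,|\nabla f|^2+(1-2\,z)\,f^2\big)\,d\sigma\,.
\]
Projecting from the opposite pole replaces $z$ by $-z$, and the average of the two inequalities is the one we want. Equality in the average implies equality in \eqref{Ineq:DD}. Then $f^2\,g=u^2\,|dx|^2$ is a multiple of $\psi^*g$, with $\psi(x)=\sqrt b\,(x-x_0)$.

For a general $M$ with $\Ric\ge2\,g$, let $f^*$ be the symmetric decreasing function on $\Sp^3$ which has the same distribution as $f$, for the two probability measures. By the symmetrization theorem of P.~B\'erard and D.~Meyer \cite{BM}, a consequence of the L\'evy--Gromov inequality \cite{Gr}, we have $\int_{\Sp^3}|\nabla f^*|^2\,d\sigma\le\int_M|\nabla f|^2\,d\sigma$. The inequality on $M$ follows from the one on $\Sp^3$.
\end{proof}

\section{Regularity of the dual field}\label{App:Regularity}

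\begin{lem}\label{Lem:Regularity} If $A\in H^1$ and if $E=\nabla W_\delta(B_A)$ solves $\curl_AE=\mu\,B_A$ in the sense of distributions, then $E\in H^1$.
\end{lem}

\begin{proof} In this proof, constants may depend on $A$, $\mu$ and $\delta$. Write $F=F_A$. By \eqref{Eqn:Dual}, $*F=\mathsf b(E)$ with $\mathsf b(E):=[\,|E|\,]_\delta\,E$. The map $\mathsf b$ is the gradient of a function whose Hessian lies between $\delta$ and $2/\delta$, so it is Lipschitz and strongly monotone. We know that $E\in L^2$. By the equation and Bianchi's identity, $dE$ and $dF$ are integrable, with
\begin{equation}\label{Ineq:Sources}
|dE|+|dF|\le C\,(1+|A|)\,|E|\,.
\end{equation}

We claim that, if $dE$ and $dF$ are in $H^{\gamma-1}$ for some $\gamma\in(0,1]$, then $E\in H^{\gamma'}$ for all $\gamma'<\gamma$, and $E\in H^1$ if $\gamma=1$. Let $\phi_\varepsilon$ be the flow of a smooth vector field, with $|\varepsilon|\le1$, and let $E_\varepsilon:=\phi_\varepsilon^*E-E$, $F_\varepsilon:=\phi_\varepsilon^*F-F$. As $\phi_\varepsilon^*g=g+O(\varepsilon)$, we have $*F_\varepsilon=\mathsf b(E+E_\varepsilon)-\mathsf b(E)+O(\varepsilon)$ in $L^2$. Hence
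\[
\delta\,\|E_\varepsilon\|_2^2\le\int_M\ip{E_\varepsilon}{*F_\varepsilon}\,d\sigma+C\,|\varepsilon|\,\|E_\varepsilon\|_2\,,\qquad\|F_\varepsilon\|_2\le C\,\big(\|E_\varepsilon\|_2+|\varepsilon|\big)\,.
\]
There is no nonzero harmonic $1$-form on $M$. The Hodge decomposition thus reads $E_\varepsilon=d\varphi+\omega$, with $\|\varphi\|_{H^1}\le C\,\|E_\varepsilon\|_2$ and $\|\omega\|_2\le C\,\|dE_\varepsilon\|_{H^{-1}}$, and it shows that
\[
\int_M\ip{E_\varepsilon}{*F_\varepsilon}\,d\sigma\le C\,\|E_\varepsilon\|_2\,\|dF_\varepsilon\|_{H^{-1}}+C\,\|F_\varepsilon\|_2\,\|dE_\varepsilon\|_{H^{-1}}\,.
\]
Since $d$ commutes with $\phi_\varepsilon^*$, the two $H^{-1}$ norms are $O(|\varepsilon|^\gamma)$. We conclude that $\|E_\varepsilon\|_2\le C\,|\varepsilon|^\gamma$. The claim follows from the characterization of Sobolev spaces by difference quotients.

We now use the claim three times, with \eqref{Ineq:Sources} and $A\in L^6$. First, $dE$ and $dF$ are in $L^{3/2}\subset H^{-1/2}$, so that $E\in H^{2/5}\subset L^{30/11}$. They are then in $L^{15/8}\subset H^{-1/10}$, so that $E\in H^{1/2}\subset L^3$. They are therefore in $L^2$, and $E\in H^1$.
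\end{proof}

\begin{thebibliography}{99}\small

\bibitem{vBH} P.~van Baal and N.D.~Hari Dass, \emph{The theta dependence beyond steepest descent}, Nuclear Phys. B 385 (1992), 185--226.

\bibitem{BP} C.~Bavard and P.~Pansu, \emph{Sur le volume minimal de $\R^2$}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 479--490.

\bibitem{BPST} A.A.~Belavin, A.M.~Polyakov, A.S.~Schwartz and Yu.S.~Tyupkin, \emph{Pseudoparticle solutions of the Yang--Mills equations}, Phys. Lett. B 59 (1975), 85--87.

\bibitem{BM} P.~B\'erard and D.~Meyer, \emph{In\'egalit\'es isop\'erim\'etriques et applications}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 513--541.

\bibitem{BL} J.-P.~Bourguignon and H.B.~Lawson, \emph{Stability and isolation phenomena for Yang--Mills fields}, Comm. Math. Phys. 79 (1981), 189--230.

\bibitem{CCL} E.A.~Carlen, J.A.~Carrillo and M.~Loss, \emph{Hardy--Littlewood--Sobolev inequalities via fast diffusion flows}, Proc. Natl. Acad. Sci. USA 107 (2010), 19696--19701.

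\bibitem{DD} M.~del Pino and J.~Dolbeault, \emph{Best constants for Gagliardo--Nirenberg inequalities and applications to nonlinear diffusions}, J. Math. Pures Appl. 81 (2002), 847--875.

\bibitem{EGP} A.~Enciso, W.~Gerner and D.~Peralta-Salas, \emph{Optimal metrics for the first curl eigenvalue on 3-manifolds}, arXiv:2305.06681.

\bibitem{Gr} M.~Gromov, \emph{Paul L\'evy's isoperimetric inequality}, Appendix C of \emph{Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, 1999.

\bibitem{GKS} M.~Gursky, C.L.~Kelleher and J.~Streets, \emph{A conformally invariant gap theorem in Yang--Mills theory}, Comm. Math. Phys. 361 (2018), 1155--1167.

\bibitem{Ob} M.~Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. 6 (1971), 247--258.

\bibitem{OCS} D.M.~Ostrovsky, G.W.~Carter and E.V.~Shuryak, \emph{Forced tunneling and turning state explosion in pure Yang--Mills theory}, Phys. Rev. D 66 (2002), 036004.

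\bibitem{Ri} T.~Rivi\`ere, \emph{Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$}, Comm. Anal. Geom. 6 (1998), 427--483.

\bibitem{Uh} K.~Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982), 31--42.

\bibitem{WZ1} G.~Wang and M.~Zhang, \emph{The sharp curl-Sobolev inequality}, arXiv:2607.23827.

\bibitem{WZ2} G.~Wang and M.~Zhang, \emph{The curl-Yamabe problem}, arXiv:2609.13998.

\bibitem{We1} K.~Wehrheim, \emph{Anti-self-dual instantons with Lagrangian boundary conditions II: Bubbling}, arXiv:math/0401377.

\bibitem{We2} K.~Wehrheim, \emph{Uhlenbeck compactness}, European Mathematical Society, 2004.

\bibitem{Zh} M.~Zhang, \emph{The sharp Chern--Simons--Sobolev inequality and its variants}, arXiv:2610.29769.

\end{thebibliography}

\end{document}
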